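\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}
\title{Scalar Curvature Estimates for the Ricci Flow\\ in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper contains a curvature estimate and several convergence theorems for the Ricci flow
\begin{equation}
\frac{\partial g}{\partial t}=-2Ric
\end{equation}
on closed four-manifolds. The convergence theorems assume only a scale invariant upper bound for the scalar curvature $R$.

Ye [Y, Theorem A-2] and Wang [W1] proved that a flow on a closed $n$-manifold extends past a finite time if $|Rm|$ lies in $L^{\frac{n+2}{2}}$ of space-time. It is natural to ask whether $Rm$ can be replaced by $R$. For $n\le3$ this follows from Hamilton--Ivey pinching. For $n\ge4$ it was known under a further hypothesis: a lower Ricci bound [W1], a Type I bound [LS], or the same integral bound for the Weyl tensor [MC]. The question contains the problem of bounded scalar curvature, which was studied for $n=4$ in [BZ] and [Si]. Recent preprints of OpenAI show that bounded $R$ implies extension when $n=4$ [O2], and that it does not when $n$ is large [O1]. We answer the question affirmatively for $n=4$, where $\frac{n+2}{2}=3$.

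\head{Notations} In the theorems of this section, $g(t)$, $0\le t<T<\infty$, is a Ricci flow on a closed four-manifold $M$. We let $Y$ be a number such that Perelman's entropy satisfies $\mu(g(0),\tau)\ge-Y$ for $0<\tau\le 2T$; there always is one. We write $R_+=\max\{R,0\}$ and $dq=dvol_{g(t)}$, and $B(x,s,t)$ is a geodesic ball of $g(t)$. The curvature radius is
\[
r(x,t)=\sup\{s>0:\ |Rm|(\cdot,t)\le s^{-2}\mbox{ on }B(x,s,t)\}.
\]
For a tensor $S$ we set $|S|_k=\sum_{l\le k}r^l|\nabla^lS|$. The Euclidean metric is $g_E$. We say that the flow \emph{extends} if $g(t)$ converges smoothly to a metric on $M$ as $t\to T$, and hence continues beyond $T$.

\medskip\noindent{\bf Type A}\medskip

The first theorem says that a singularity always has a blow-up which is not Ricci-flat. The second is the scalar version of Ye's theorem.

\head{Theorem A-1} {\it For each $Y$ there is $\delta_0=\delta_0(Y)>0$ with the following property. If
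\begin{equation}\label{hyp}
\limsup_{t\to T}\ \max_{x\in M}\ \min\{r(x,t)^2,\,T-t\}\,R(x,t)<\delta_0,
\end{equation}
then $|Rm|$ is bounded on $M\times[0,T)$.}

\head{Theorem A-2} {\it The flow extends if}
\begin{equation}
\int_0^T\int_M R_+^3\,dq\,dt<\infty .
\end{equation}

\head{Remark 1} The shrinking sphere shows that the exponent $3$ cannot be lowered. The volume is bounded on $[0,T)$, so Theorem A-2 contains the theorem of [O2]. By [O1] and products with flat tori, its analogue is false in all large dimensions.

\medskip\noindent{\bf Type B}\medskip

These results cover the remaining critical norms of $R$, including the endpoints.

\head{Theorem B-1} {\it There is $\delta_1=\delta_1(Y)>0$ such that the flow extends if any one of
\[
\limsup_{t\to T}\,(T-t)\max_MR,\qquad
\limsup_{\lambda\to\infty}\,\lambda^3\iint_{\{R>\lambda\}}dq\,dt,\qquad
\limsup_{t\to T}\int_MR_+^2\,dq
\]
is less than $\delta_1$.}

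\head{Theorem B-2} {\it Let $2<p\le\infty$ and $\frac2p+\frac1{p_*}=1$. The flow extends if $\int_0^T\|R_+\|_{L^p(M,g(t))}^{p_*}dt<\infty$.}

\head{Remark 2} All three quantities in Theorem B-1 are finite on the shrinking sphere, so smallness is needed. The first criterion says that $R$ blows up at least at the Type I rate along a sequence of times. This was known for Type I flows [EMT] and at Type I points [BDM]. For general flows, [W2] gives this rate for $(\max|Rm|\cdot\max|R|)^{1/2}$. Theorem B-2 removes the lower Ricci bound from the scalar criterion of [DM] when $n=4$.

\head{Remark 3} Two questions are left open. We do not treat the dimensions $n\ge5$ below the range of [O1]. We also do not exclude a flat tangent cone accompanied by non-Ricci-flat blow-ups at smaller scales, and so we obtain no bound for $\liminf(T-t)\max R$.

\medskip
The proof uses two substantial results as black boxes: Bamler's structure theory [B2], and the inequality for trees of Ricci-flat spaces in the preprint [O3]. Both are stated in Subsection 2.1. The plan is that of [O2]. One follows the outermost bubble, attaches an asymptotically locally Euclidean (ALE) end to it, and compares the growth of the renormalized Einstein--Hilbert functional with the tree inequality. The use of the Bianchi identity on necks and of a maximal function in time also appears there.

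The argument of [O2] rests on the bounds $|R|\le C$, $|Ric|\le Cr^{-1}$ and $\int|Rm|^2dq\le C$. None of these is available under (\ref{hyp}), and this causes three difficulties. The term $-R^2$ in the variation of the functional is no longer negligible (Lemma 2.7). The end must be attached without losing even a logarithm of the length of the neck (Lemma 2.11 and Claim 2). Finally, the inner necks are not known to have the decay required in [O3], and we have to shorten them (Claim 4).

\section{Curvature Estimates}

This section is the proof of Theorem A-1. Volume elements are omitted from integrals.

\subsection{Quoted results}

We use noncollapsing and pseudolocality [P], backward pseudolocality [B2], and Shi's estimates [Sh] in the following form. There is $c=c(Y)>0$ such that, if $s\le r(x,t)$ and $s^2\le\min\{t,T-t\}$, then $s^{2+k}|\nabla^kRm|\le C_k$ on $B(x,cs,t)\times[t-c^2s^2,t+c^2s^2]$, and the injectivity radius at $(x,t)$ is at least $cs$. Since $Ric$ solves a linear heat equation, it follows for $s=r(x,t)$ that
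\begin{equation}\label{interior}
s^4|Ric|_k^2(x,t)\le C_ks^{-2}\int_{t-c^2s^2}^t\int_{B(x,cs,t)}|Ric|^2 .
\end{equation}

The next statement collects results of [B2, Section 2], in particular Theorems 2.4, 2.5, 2.16, 2.18 and 2.46.

\head{Theorem 2.1 (Bamler)} {\it Let $g_i$ be Ricci flows on closed four-manifolds over $(-T_i,0)$, with $T_i\to\infty$. Let $\nu_i$ be conjugate heat kernel measures based at the (possibly singular) time $0$, with Nash entropy at least $-Y$. Then a subsequence converges to a metric flow. Its regular part has full measure, the metrics and measures converge smoothly there, and the Nash entropies converge.

Suppose that $\int R\,d\nu_i\to0$ and $\iint|Ric|^2d\nu_i\,dt\to0$ on compact time intervals. Then the limit is the static flow of a complete connected Ricci-flat orbifold $X$ with isolated singularities. If moreover the limiting entropy is a constant $W$, then $X=\R^4/\Gamma$ with $|\Gamma|=e^{-W}$, and the measure is Gaussian. The tangent flows at infinity of a static limit are such cones, with smooth convergence away from the vertex.}

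\medskip
Consider a four-manifold with one end $\{|x|>x_0\}/\Gamma$, on which $g-g_E=O(|x|^{-q})$ with derivatives, where $q>1$. Set
\[
E(g)=\lim_{s\to\infty}\Big(\int_{|x|<s}R-\int_{|x|=s}(\partial_jg_{ij}-\partial_ig_{jj})\frac{x_i}{|x|}\Big).
\]
This is independent of the chart, it scales like length squared, and
\begin{equation}\label{var}
DE_g(\dot g)=\int\langle\tfrac12Rg-Ric,\dot g\rangle
\end{equation}
for variations with the same decay; see [Ba], [DO] and [O3, Lemma 2.1].

Now fix a finite rooted tree of Ricci-flat four-manifolds $(V_v,h_v)$. Each $V_v$ is the union of a compact core, one exterior end, and one punctured end for each child. The ends have Cartesian charts modulo finite groups acting freely on $S^3$. Along an edge the two groups agree and are nontrivial. Write $d=|\log|x||$ on each end. Given a length $L_e$ for the edge from a parent $p$ to a child $c$, cut both ends at $d=L_e$ and glue them by $x_p=e^{-2L_e}x_c$. Define scales by $\lambda_{root}=1$ and $\lambda_c=e^{-2L_e}\lambda_p$.

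Fix $\gamma>0$ and $q>1$. Let $\varpi$ equal $1$ on the cores, $e^{-\gamma d}$ on the joined ends, and $|x|^{-q}$ on the exterior end of the root. Let $\rho$ equal $\lambda_v$ on the cores and $\lambda_v|x|$ on the ends.

\head{Theorem 2.2 ([O3, Theorem 2.2])} {\it Let $g_i$ be metrics on such glued manifolds, with all $L_e\to\infty$ and with $\lambda_v^{-2}g_i\to h_v$ on compact subsets of each $V_v$. Assume that, in the end charts, $h_v-g_E$ and $\lambda_v^{-2}g_i-g_E$ are $O(\varpi)$ with $20$ scaled derivatives, uniformly in $i$. Assume also that
\[
\sum_{l\le10}\rho^{2+l}|\nabla^lRic(g_i)|\le C\varepsilon_i\varpi,\qquad\varepsilon_i\to0 .
\]
Then $E(g_i)=o(\varepsilon_i)$.}

\subsection{Blow-up limits}

Assume that Theorem A-1 fails for some $Y$. Then there are flows $g_i$ with unbounded curvature for which the left side of (\ref{hyp}) is less than $1/i$. Let $\nu_i$ be a limit of conjugate heat kernel measures of $g_i$, based at points along which the curvature blows up. Its Nash entropy $\mathcal N_i(\tau)$ is monotone. By [B1, Theorem 10.2] it lies between $-Y$ and a negative absolute constant. We move the singular time to $0$, rescale, and pass to a subsequence, so that $g_i$ is defined on $[-2i,0)$ and
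\begin{equation}\label{small}
\min\{r^2,|t|\}\,R\le 1/i,\qquad \mathcal N_i\to W<0\ \mbox{ uniformly on }(0,i].
\end{equation}
We usually drop the index $i$. All assertions are made for large $i$, the symbol $o(1)$ refers to $i\to\infty$, and constants are independent of $i$ and $t$.

Every blow-up limit of this sequence is static. Indeed, $R\ge-o(1)$ by the maximum principle, so (\ref{small}) gives $R=0$ on the regular part of the limit. At time $\tau$ before the base point we have $\int R\,d\nu\le2/\tau$ by [B1], and $\frac{d}{dt}\int R\,d\nu=2\int|Ric|^2d\nu$. Hence $R$ is bounded in $L^2(d\nu\,dt)$ on compact time intervals. The regular part has full measure, so $R\to0$ in $L^1(d\nu\,dt)$. The same identity now gives the hypotheses of the second part of Theorem 2.1.

We measure flatness by
\[
\omega(x,t)=r^2\sup_{B(x,r/2,t)}|Rm|,\qquad r=r(x,t).
\]

\head{Lemma 2.3} {\it Let $t_i\in[-1,0)$ and $r(x_i,t_i)^2\le|t_i|$. Rescale so that $r(x_i,t_i)=1$, and shift $t_i$ to $0$. Then a subsequence converges smoothly to the static flow on $X_{reg}\times(-\infty,c^2/4]$, and $r$ and $\omega$ converge as well. Here $X$ is a Ricci-flat orbifold with finitely many singular points and one end. The end is asymptotic to $\R^4/\Gamma_X$, with $1<|\Gamma_X|\le e^Y$. If $X$ is flat on an open set, it is this cone. Otherwise the group of each singular point has order less than $|\Gamma_X|$.}

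\head{Proof} Apply Theorem 2.1 with base point $(x_i,c^2/2)$. By local regularity, $x_i$ converges to a regular point. The tangent flows at infinity provide almost flat annuli in $X$ at all large scales. Annuli of comparable scales overlap, because each carries most of the heat measure. They therefore form an asymptotically conical end. There is no other end, by the splitting theorem [BoZ].

Define $r$ on $X$ by giving infinite curvature to the singular points. It is the limit of the curvature radii, since noncollapsed balls of bounded curvature have smooth limits. In particular $X\ne\R^4$. The remaining assertions follow from analyticity and from Bishop--Gromov comparison with its equality case. \qed

It follows that
\begin{equation}\label{ricsmall}
r^2|Ric|_k=o(1)\quad\mbox{uniformly on }\{r^2\le|t|,\ t\ge-1\}.
\end{equation}
It also follows that, near a point of this set where $\omega$ is small, the flow is close to a nontrivial static flat cone on a large backward parabolic region, with $r$ close to $|x|$. Fix a small $\delta>0$. We patch the functions $|x|$ by a partition of unity and obtain a smooth function $\varrho$ on $\{\omega\le2\delta\}$. The quantities
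\begin{equation}\label{radial}
\varrho/r-1,\qquad|\nabla\varrho|-1,\qquad\nabla^2\varrho^2-2g,\qquad\partial_t\varrho^2
\end{equation}
are as small as we wish if $\delta$ is small. A \emph{neck} is a region $\{\varrho_-\le\varrho\le\varrho_+\}\cong S^3/\Gamma'\times[\varrho_-,\varrho_+]$ of a time slice on which $\omega\le\delta$. Its dyadic annuli are denoted by $A_j=\{2^j\le\varrho\le2^{j+1}\}$.

Next apply Theorem 2.1 to $\nu_i$. By (\ref{small}), for every $t\in[-1,0)$ the flow at scale $\sqrt{|t|}$ is $o(1)$-close to a cone $\R^4/\Gamma$ with $|\Gamma|=e^{-W}>1$. The closeness holds in a time-independent chart over $[4t,t/4]$. Charts for comparable times overlap, since each carries most of $\nu_i$. Let $\Omega(t)$ be the component of $\{r(\cdot,t)<\sqrt{|t|}\}$ which contains the sphere $|x|=\frac12\sqrt{|t|}$ of this chart.

\head{Lemma 2.4} {\it Let $t_i\in[-1,0)$. Along a subsequence there is a finite rooted tree of nonflat orbifolds $X_v$ as in Lemma 2.3, with scales $\lambda_v$ and with one child for each singular point, such that $\Omega(t_i)$ is the union of the following pieces:
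\begin{itemize}
\item domains which converge at the scale $\lambda_v$ to compact regular parts of $X_v$;
\item an outer neck with group of order $|\Gamma|$, from the scale $\sqrt{|t_i|}$ to $\lambda_{root}=o(\sqrt{|t_i|})$;
\item for each edge, an inner neck with a smaller nontrivial group, from the scale $\lambda_p$ to $\lambda_c=o(\lambda_p)$.
\end{itemize}
Moreover, $\omega\to0$ along every sequence of neck points which leaves the compact regular parts of all the $X_v$.}

\head{Proof} This is the usual bubbling argument, as in [Bn]. Follow the outer neck inward until a point with $\omega=\delta$ is met. This must happen, since $r$ has a positive minimum. The limit at that point is a nonflat $X_{root}$, and the neck converges to its end. Each singular point of $X_{root}$ starts a new neck, which we follow in the same way. The orders of the groups decrease strictly, so the process stops. The pieces form a compact domain whose only boundary is the outer sphere, and hence they cover $\Omega(t_i)$. A limit at an intermediate scale of a neck has a singular point whose group has the same order as the group of its end. It is therefore flat. \qed

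In particular, the sphere $|x|=\frac12\sqrt{|t|}$ bounds a fixed compact domain, and a point with $r\ll\sqrt{|t|}$ cannot enter or leave $\Omega(t)$. Define the scale of the outermost bubble by
\[
\ell(t)=\sup\{r(x,t):\ x\in\Omega(t),\ \omega(x,t)\ge\delta\}.
\]
In Lemma 2.4, $\ell(t_i)$ is comparable to $\lambda_{root}$. Arguing by contradiction, we obtain the following statements, uniformly in $t\in[-1,0)$.
\begin{itemize}
\item[(a)] $\ell(t)=o(\sqrt{|t|})$, and $vol(\Omega(t)\cap\{r\le s\})\le Cs^4$ for all $s$.
\item[(b)] For each $\delta'>0$ there is $K'$ such that $\Omega(t)\cap\{r\ge K'\ell(t)\}$ lies in the outer neck and has $\omega\le\delta'$.
\item[(c)] There is $\delta_*>0$ such that $r>\ell(t)$ at each point of $\Omega(t)$ where $\omega\le\delta_*$ and the approximating cone has a group of order $|\Gamma|$.
\end{itemize}
From now on, sets such as $\{r\le s\}$ are taken inside $\Omega(t)$.

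\head{Lemma 2.5} {\it For each $\delta'>0$ there is $c'>0$ with the following property. Let $J$ be a time interval on which $16s^2\le|t|$, and let $A\subset M$. Suppose that at some time in $J$ the metric $s^{-2}g$ on $A$ is $c'$-close in $C^2$ to $\{1\le|x|\le2\}/\Gamma'$, where $1<|\Gamma'|\le|\Gamma|$, and that $s/2\le r\le4s$ on $A$ at that time. Suppose also that
\[
\int_J\ \sup_{A\cap\{s/2\le r\le4s\}}|Ric|_2\,dt\le c'.
\]
Then throughout $J$ we have $\omega\le\delta'$ and $|r/(s|x|)-1|\le\delta'$ on $A$, and the approximating cone has a group of order $|\Gamma'|$.}

\head{Proof} As long as $s/2\le r\le4s$ on $A$, the metric stays $Cc'$-close to the flat one. By continuity, it suffices to deduce the conclusion from these two facts. If this fails as $c'\to0$, Lemma 2.3 gives a cone $\R^4/\Gamma''$ in whose regular part the flat annulus embeds isometrically. The embedding lifts to a Euclidean motion which is equivariant for an injection $\Gamma'\to\Gamma''$. Nontrivial elements of these groups fix only the origin, so the motion fixes the origin. Since the annulus is embedded, $|\Gamma'|=|\Gamma''|$. Thus the conclusion holds in the limit, a contradiction. \qed

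For a large constant $K$, to be fixed in Subsection 2.5, set
\[
m(t)=\ell(t)^{-2}\sup_{\{r\le K\ell(t)\}}r^2|Ric|_2 .
\]

\head{Lemma 2.6} {\it There are $K_1>1$ and $c_1>0$ such that, if $K\ge K_1^4$ and $\int_Jm\,dt\le c_1$ on an interval $J$, then $\ell(t')\le K_1\ell(t)$ for all $t,t'\in J$.}

\head{Proof} Take $c'$ from Lemma 2.5 for $\delta'=\delta_*$. By (b), for large $K_1$ the outer neck at time $t$ contains an annulus as in that lemma, with $s=K_1\ell(t)/4$. If the lemma applies between $t$ and $t'$, then (c) gives $\ell(t')\le K_1\ell(t)$. By smoothness, it applies on a short interval around any given time. It also applies on any subinterval of $J$ on which $\ell$ varies by a factor at most $K_1^3$, because $|Ric|_2\le CK_1^6m$ on the annulus. So a subinterval on which $\ell$ varies by a factor at most $K_1$ can always be enlarged. \qed

The next lemma shows that $R$ is small compared with $Ric$ on average. Set
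\[
F(h,t)=h^{-3}\int_{t-h^2}^t\int_{\{r\le h\}}r\,|Ric|^2 .
\]

\head{Lemma 2.7} {\it For each $\theta>0$ there is $N$ such that, whenever $x\in\Omega(t)$ and $s=r(x,t)\le4^{-N}\sqrt{|t|}$,}
\[
s^4R(x,t)^2\le\theta\sum_{l=0}^N2^{-l}F(2^ls,t).
\]

\head{Proof} Otherwise take counterexamples with $N,i\to\infty$, and rescale as in Lemma 2.3. By (\ref{interior}), the tensors $Ric/|R(x,t)|$ subconverge smoothly on $X_{reg}\times(-\infty,0]$ to a tensor $S$. Let $\Delta_L$ be the Lichnerowicz Laplacian, and let $\mathcal B=\dv-\frac12d\tr$. Then $|\tr S|=1$ at the base point, and
\begin{equation}\label{limS}
\partial_tS=\Delta_LS,\qquad\mathcal BS=0,\qquad\int_{-h^2}^0\int_{\{r\le h\}}r|S|^2\le Ch^4\quad(h\ge1).
\end{equation}

Lift $S$ to a uniformizing chart at a singular point. On bounded time intervals, the Cauchy--Schwarz inequality gives $\iint_{|x|\le h}|S|\le Ch^{3/2}$ for small $h$. Cutting off at radius $h$, we see that $\mathcal BS=0$ holds across the axis $x=0$. We also see that the distribution $(\partial_t-\Delta_L)S$ annihilates the test tensors which vanish on the axis. It is thus the product of the Dirac mass at $x=0$ with a matrix-valued distribution $Z(t)$. On a Ricci-flat space $\mathcal B\Delta_L=\Delta\mathcal B$, so $\mathcal B$ annihilates this product. This means $Z=\frac12(\tr Z)g$, whence $Z=0$. Hence $S$ is smooth on the orbifold.

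Now $\tr S$ solves the heat equation on $X$. The mean value inequality and (\ref{limS}) give
\[
1\le Ch^{-6}\int_{-h^2}^0\int_{B_h}|\tr S|\le Ch^{-6}\cdot h^2\cdot h^{5/2}
\]
for all large $h$, which is absurd. \qed

\subsection{Necks}

Let $G=Ric-\frac12Rg$, and let $P$ be the double dual of $Rm$. Both are divergence free, and their norms are comparable to $|Ric|$ and $|Rm|$. With $\nabla_t$ the time derivative in an evolving orthonormal frame,
\begin{gather*}
(\nabla_t-\Delta)G=Rm*G,\qquad(\nabla_t-\Delta)\nabla G=Rm*\nabla G+\nabla Rm*G,\\
\Delta P=Rm*P+O(|\nabla^2Ric|).
\end{gather*}
On a neck, let $\chi=\chi(\varrho)$ be a cutoff which equals $1$ except on the two boundary dyadic annuli. We call their union $A_\partial$.

\head{Lemma 2.8} {\it There is $a\in(0,\frac14)$ such that the following holds for small $\delta$. On a family of necks, let $|(\nabla_t-\Delta)S|\le C|Rm||S|+f$. Let $w(\varrho,t)>0$ satisfy $|\partial_t\log w|\le a\varrho^{-2}$, and put $\beta=\varrho\,\partial_\varrho\log w$. Assume either that $|\beta|\le\frac34$, or that $\dv S=0$ and $-\frac34\le\beta\le1+a$. Then
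\begin{equation}\label{energy}
\frac{d}{dt}\int\chi^2w^2|S|^2+\frac1C\int\chi^2w^2\varrho^{-2}|S|^2\le C\int_{A_\partial}w^2\varrho^{-2}|S|^2+C\int w^2\varrho^2f^2 .
\end{equation}
At a single time, the same holds with $\nabla_t$ and $\frac{d}{dt}$ omitted.}

\head{Proof} We suppress the terms supported in $A_\partial$. Put $U=\varrho\chi wS$, and let $\delta'$ denote a constant which is small with $\delta$. By (\ref{radial}), $\Delta\varrho^{-1}$ is close to $-\varrho^{-3}$. Integration by parts gives
\begin{equation}\label{hardy}
-\int\chi^2w^2\langle S,\Delta S\rangle\ge\int\varrho^{-2}|\nabla U|^2+\int(1-\beta^2-\delta')\varrho^{-4}|U|^2 .
\end{equation}
If $|\beta|\le\frac34$, the right side controls $\int\varrho^{-4}|U|^2$.

Suppose that $\dv S=0$, and let $V=U(\varrho\nabla\varrho,\cdot)$. Then $\nabla V=U+O(\varrho|\nabla U|+\delta'|U|)$. Pair this with $\varrho^{-4}U$ and integrate by parts to get
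\[
\int\varrho^{-4}|U|^2\le C\int\varrho^{-2}|\nabla U|^2+C\int\varrho^{-6}|V|^2 .
\]
Since $\dv U=(1+\beta)\varrho^{-2}V$, we have $|V|\le C\varrho^2|\nabla U|$ where $\beta\ge0$. Therefore
\[
\int\varrho^{-4}|U|^2\le C\int\varrho^{-2}|\nabla U|^2+C\int_{\{\beta<0\}}\varrho^{-4}|U|^2,
\]
with $C$ independent of $a$. We have $1-\beta^2\ge\frac7{16}$ where $\beta<0$, and $1-\beta^2\ge-3a$ everywhere. So for small $a$ the right side of (\ref{hardy}) again controls $\int\varrho^{-4}|U|^2$.

The remaining terms in the time derivative are bounded by $C(a+\delta')\varrho^{-4}|U|^2$ and the source term. They are absorbed. \qed

\head{Lemma 2.9} {\it {\rm(i)} After rescaling, let $\{B^{-1}\le\varrho\le B\}$ be a family of necks over $[t-B^2,t]$, where $B\ge8$. Suppose that $r^2|Ric|\le u(s)$ on it at time $s$, and that $\int_{t-h}^tu^2\le\varepsilon^2h$ for $1\le h\le B^2$. Then $|Ric|_k\le C_k\varepsilon B^{-a}$ on $\{\varrho=1\}$ at time $t$.

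{\rm(ii)} On a neck at one time, let $q_l=\sup_{A_l}r^2|Ric|_{k+4}$, and let $\omega_+$ be the supremum of $r^2|Rm|$ on the outer boundary annulus. Then, on each $A_j$ not adjacent to $A_\partial$,
\[
r^2|Rm|_k\le C(\varrho_-/2^j)^a+C\omega_+(2^j/\varrho_+)^a+C\sum_l2^{-a|j-l|}q_l .
\]

{\rm(iii)} A neck has a chart into $\R^4/\Gamma'$, with $|x|$ comparable to $\varrho$, in which the scaled $C^k$ norm of $g-g_E$ on $A_j$ is at most $C\sup r^2|Rm|_{k+2}$. The supremum is over the neighboring annuli.}

\head{Proof} (i) Apply (\ref{energy}) to $G$ with $w=\varrho^{1+a}(\varrho^2+1+a(t-s))^{-3/4}$. Integrate from a time $s\in[t-B^2,t-B^2/2]$ at which $u\le2\varepsilon$. The initial term and the outer boundary term are at most $C\varepsilon^2B^{2a-1}$. The inner boundary term is at most
\[
CB^{-2a}\int(1+t-s)^{-3/2}u(s)^2ds\le C\varepsilon^2B^{-2a}.
\]
Now use (\ref{interior}).

(ii) Apply the static form of (\ref{energy}) to $P$ with $w=\varrho\min\{\varrho/2^j,2^j/\varrho\}^a$, and use interior elliptic estimates.

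(iii) This is the construction of [BKN] and [Bn]. Let $\epsilon$ be the stated supremum. The universal cover of an annulus has a coframe which is parallel up to $C\epsilon$. Approximate primitives of it give a chart with error $C\epsilon$, and averaging over $\Gamma'$ makes the chart equivariant. Adjacent charts differ by an isometry of the cone up to $C\epsilon$. We compose successively with these isometries and patch. \qed

\subsection{Ends}

In this subsection all objects on $\R^4$ are $\Gamma$-equivariant. In particular, vector fields vanish at the origin. Let $\|\cdot\|_j$ be the scaled H\"older norm on $\{2^{j-1}\le|x|\le2^{j+1}\}$ for $j\ge1$, and on $B_2$ for $j=0$. We use the order $30+\frac12$ for metrics, and one order less for each derivative taken.

Fix a small $\vartheta>0$. For $e\le\vartheta$, an \emph{$e$-end} is a metric $g$ on $\R^4$ such that
\[
\sum_j\|g-g_E\|_j\le\vartheta,\qquad\|Ric\|_j\le e\,2^{-7j/2}\ \mbox{ on }\{|x|\ge1\}.
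\]
The part $\{|x|\ge1\}/\Gamma$ is what we attach to a compact manifold. The unit ball is an auxiliary filling.

\head{Lemma 2.10} {\it An $e$-end has harmonic coordinates in which $\|g-g_E\|_j\le C\vartheta2^{-3j/2}$. If two $e$-ends $g,g'$ coincide on $B_2$ and are attached along $\{1\le|x|\le2\}/\Gamma$ to the same compact Riemannian manifold, then $|E(g)-E(g')|\le Ce^2$.}

\head{Proof} Put $\vartheta_j=\|g-g_E\|_j$. We seek $y=x+u$ with $\Delta_gu=-\Delta_gx$. The right side has size $C2^{-j}\vartheta_j$ on the $j$-th annulus. The Newton potential of this piece vanishes at the origin. It is $O(\vartheta_j|x|)$ for $|x|\le2^j$, and $O(\vartheta_j2^{3j}|x|^{-2})$ beyond. Since $\sum\vartheta_j\le\vartheta$, iteration gives a solution with $2^{-j}\|u\|_j\le C\vartheta$ and $2^{-j}\|u\|_j\to0$.

In the coordinates $y$ write $g=g_E+k$. Then $k\to0$ at infinity, and
\begin{equation}\label{harm}
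g^{bc}\partial_b\partial_ck=-2Ric+O(|\partial k|^2).
\end{equation}
Hence $g^{bc}\partial_b\partial_c|k|^2\ge-C\vartheta^2\langle y\rangle^{-7/2}$, where $\langle y\rangle^2=1+|y|^2$. The barrier $\langle y\rangle^{-3/2}$ gives $k=O(\vartheta\langle y\rangle^{-3/4})$, and Schauder estimates give the same for the scaled derivatives. Then the flat Laplacian of $k$ is $O(\vartheta\langle y\rangle^{-7/2})$, which proves the first assertion.

Let $y',k'$ belong to $g'$. On $y'(B_2)$, the map $\psi=y\circ y'^{-1}$ is an isometry from $g_E+k'$ to $g_E+k$, and it fixes $0$. We rotate $y'$ by the orthogonal polar factor of $d\psi(0)$, which commutes with $\Gamma$. This makes $d\psi(0)$ symmetric and positive.

Let $D$ be the $C^{2,1/2}$ norm of $k-k'$ with weight $\langle y\rangle^{3/2}$. The isometry condition at $0$ gives $|d\psi(0)-I|\le CD$. Integrating the transformation law of the Christoffel symbols, we get $\|\psi-id\|_{C^3}\le CD$. In $B_{7/4}$ the Ricci tensors of $g_E+k$ and $g_E+k'$ are related by $\psi$, so they differ by $O(\vartheta D)$. Outside $B_{3/2}$ both are $O(e\langle y\rangle^{-7/2})$. Subtracting the two equations (\ref{harm}) gives $D\le Ce+C\vartheta D$. Hence $D\le Ce$.

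Let $\Psi$ be the diffeomorphism which interpolates between the identity on $B_{3/2}$ and $y'^{-1}\circ y$ outside $B_2$. Then $\Psi^*g'-g$ vanishes on $B_{3/2}$, and it is $O(e\langle y\rangle^{-3/2})$ with two scaled derivatives. Along the segment from $g$ to $\Psi^*g'$, the Ricci tensor is $O(e\langle y\rangle^{-7/2})$ on $\{|x|\ge1\}$. Formula (\ref{var}) finishes the proof. \qed

\head{Lemma 2.11} {\it Let $\bar g$ be Euclidean outside a compact set, with $\sum_j\|\bar g-g_E\|_j\le\vartheta'$ and $\vartheta'$ sufficiently small. Let $S$ be the product of $Ric(\bar g)$ with a cutoff which is $0$ on $B_1$ and $1$ outside $B_2$. Suppose that $\sum_j2^j\|\partial S\|_j\le e\le\vartheta'$, and that $Ric(\bar g)$ has norm at most $e$ on $\{1\le|x|\le2\}$. Then there is a $Ce$-end $\hat g$ which equals $\bar g$ on $B_3$ and satisfies $\sum_j\|\hat g-g_E\|_j\le C\vartheta'$. The constant $C$ does not depend on the support of $\bar g-g_E$.}

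\head{Proof} For a symmetric tensor $h$ and a vector field $V$, put $[h,V]_j=\|h\|_j+2^j\|V\|_j$. Let $\chi_k$ be a radial cutoff which is $1$ on $B_{2^k}$ and $0$ outside $B_{2^{k+1}}$, and let $\chi_{-1}=0$.

First let $f$ be supported in $B_{2^{k+1}}$, with norm $s$ at the scale $2^k$. We claim that
\begin{equation}\label{atom}
DRic_{g_E}(h)+\mathcal L_Vg_E=f,\qquad[h,V]_j\le Cs\,4^{k-|j-k|}
\end{equation}
has a solution depending linearly on $f$. Let $u$ be the decaying solution of $\Delta u=-2f$, and let $V=-\frac12\mathcal Bu$. Then $(u,V)$ solves the equation, and $V(0)=0$. The first order Taylor polynomial of $u$ at $0$ equals $\mathcal L_\xi g_E$ for a unique polynomial vector field $\xi$ of degree at most two with $\xi(0)=0$ and $d\xi(0)$ symmetric. Put $h=u-\mathcal L_{\chi_k\xi}g_E$. This does not change the linearized Ricci tensor, and $h$ vanishes to second order at $0$. The bound in (\ref{atom}) follows.

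Let $S^k$ be the mean of $S$ on the $k$-th annulus. Summation by parts gives
\[
S=\sum_k\big((\chi_k-\chi_{k-1})(S-S^k)+\chi_k(S^k-S^{k+1})\big).
\]
The norms $s_k$ of these summands satisfy $\sum s_k\le Ce$ and $\sum4^ks_k\le C\vartheta'$. We now solve
\begin{equation}\label{nonlin}
Ric(\bar g+h)+\mathcal L_V(\bar g+h)=Ric(\bar g)-S .
\end{equation}
This reads $DRic_{g_E}(h)+\mathcal L_Vg_E=-S+Q(h,V)$, where
\[
\|Q\|_j\le C4^{-j}(\|\bar g-g_E\|_j+\|h\|_j)\,[h,V]_j,
\]
with the corresponding Lipschitz bound. Apply (\ref{atom}) to the above summands of $S$ and to the pieces $(\chi_k-\chi_{k-1})Q$. The resulting map preserves the set
\[
\sum_j[h,V]_j\le C\vartheta',\qquad\sup_j4^{-j}[h,V]_j\le Ce,
\]
and it is a contraction in the first of these norms. So (\ref{nonlin}) has a solution in this set.

Put $\tilde g=\bar g+h$, and apply $\mathcal B_{\tilde g}$ to (\ref{nonlin}). This gives
\[
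\Delta_{\tilde g}V+Ric_{\tilde g}(V)=\mathcal B_{\tilde g}(Ric(\bar g)-S).
\]
The right side is supported in $B_2$. It is $O(e)$, because $\mathcal B_{\bar g}Ric(\bar g)=0$ and both $h$ and $S$ are $O(e)$ there. No nonzero constant vector is $\Gamma$-invariant. Hence the flat Laplacian on equivariant vector fields is invertible for every decay rate in $(0,3)$. Its small perturbation above is then invertible for the rates $1$ and $\frac52$. Since $V=O(|x|^{-1})$, we conclude that $\|V\|_j\le Ce2^{-5j/2}$.

By (\ref{nonlin}), $Ric(\tilde g)=O(e|x|^{-7/2})$ outside $B_2$, with derivatives. We take $\hat g=\bar g+\zeta h$, where $\zeta$ is $0$ on $B_3$ and $1$ outside $B_4$. \qed

\subsection{Proof of Theorem A-1}

The constant $K$ in the definition of $m$ will be fixed after Claim 1, which does not depend on it. Let $c_0>0$ be small in terms of $K_1$ and $c_1$. We shall prove that
\begin{equation}\label{goal}
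|J|\int_Jm^2\,dt<c_0
\end{equation}
for every interval $J\subset[-\frac14,0)$ with $|J|\le dist(J,0)/1000$.

This gives the desired contradiction. Indeed, (\ref{goal}) implies $\int_{2t}^tm\le C\sqrt{c_0}$. Choose $n$ with $2^{n/2}>K_1$, and then $c_0$ with $Cn\sqrt{c_0}\le c_1$. By Lemma 2.6, $\ell(2^{-n}t)\ge\ell(t)/K_1$. Hence, for a fixed large $i$, the ratio $\ell(t)/\sqrt{|t|}$ is unbounded as $t\to0$. This contradicts (a).

Assume that (\ref{goal}) fails for infinitely many $i$. If the concentric interval $30J$ contains an interval of length $|J|/2$ which also violates the inequality, we replace $J$ by it. This process stops, since $m$ is locally bounded. Let $\sigma$ be the length of the final interval $J$. Move its center to the time origin, and put $I_k=[-k\sigma,k\sigma]$. Then
\begin{equation}\label{pick}
\int_Jm^2\ge\frac{c_0}\sigma,\qquad\int_{I_{15}}m^2\le\frac{120c_0}\sigma ,
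\end{equation}
and the singular time is at least $900\sigma$ away from $I_{15}$. If $60\sqrt{c_0}\le c_1$, Lemma 2.6 applies on $I_{15}$. We rescale so that $\ell(0)=1$. Then $K_1^{-1}\le\ell\le K_1$ on $I_{15}$. By (\ref{ricsmall}) we have $m=o(1)$, so $\sigma\to\infty$.

By (b), the outer neck covers $\{C\le r\le10\sqrt\sigma\}$ throughout $I_{15}$. Moreover, there are $\eta_i\to0$ such that $r^2|Rm|_{50}\le\eta_i$ on $\{\sqrt\sigma/100\le r\le10\sqrt\sigma\}$.

\head{Claim 1} {\it For $t\in I_{10}$ and $C\le\varrho\le\sqrt\sigma$,}
\[
r^2|Rm|_{40}\le C\varrho^{-a/2}+o(1)(\varrho/\sqrt\sigma)^{a/2}.
\]

By (\ref{ricsmall}), Lemma 2.9(i) applies with $\varepsilon=o(1)$ and $B=\min\{\varrho/C,\sqrt\sigma/\varrho\}$. It gives $r^2|Ric|_k\le o(1)(\varrho^{-a}+(\varrho/\sqrt\sigma)^a)$. The claim follows from Lemma 2.9(ii).

\medskip
Let $\kappa_j$ be the bound of Claim 1 at $\varrho=2^j$. Choose $j_0$ so that $\sum_{j\ge j_0}\kappa_j$ is small, and fix $K\ge K_1^4+2^{j_0+6}K_1$. For a fixed $\Lambda\ge2^{j_0+5}$, define
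\[
e(t)=\Lambda^2\Big(\frac{\eta_i}{\sigma}+\sum_{\Lambda/8\le2^j\le\sqrt\sigma}\ \sup_{A_j}\ r|\nabla Ric|_{40}\Big).
\]
Integrating inward from $\varrho=\sqrt\sigma$, we get $\Lambda^2|Ric|_{40}\le Ce(t)$ on $\{\Lambda/4\le\varrho\le\sqrt\sigma\}$. By (\ref{ricsmall}), $e=o(1)$. Below, $C$ is independent of $\Lambda$, whereas $C_\Lambda$ and the rate of $o(1)$ may depend on it.

\head{Claim 2} $\displaystyle\int_{I_5}e^2dt\le\frac{C\Lambda^{-2a}+o(1)}{\sigma}$.

\medskip
Let $\zeta(t)$ be a cutoff supported in $I_{10}$ and equal to $1$ on $I_9$, with $|\zeta'|\le1/\sigma$. Put
\[
u_j^2=2^{-4j}\int\zeta^4\int_{A_j}|G|^2,\qquad b_j^2=2^{-2j}\int\zeta^4\int_{A_j}|\nabla G|^2,\qquad X_j=\sup_{k\ge j}u_k+\sum_{k\ge j}b_k,
\]
where the indices run up to $\log_2\sqrt\sigma$. By (\ref{pick}) and the choice of $K$, we have $u_{j_0}+b_{j_0}\le C\sigma^{-1/2}$.

We multiply (\ref{energy}) by $\zeta^4$ and integrate in time. The derivative of $\zeta$ is handled by
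\[
\zeta^3\sigma^{-1}\le\epsilon\,\zeta^4\varrho^{-2}+C_\epsilon(\varrho^2/\sigma)^4\varrho^{-2}.
\]
By (\ref{ricsmall}), the last term acts on $A_k$ as a source of size $z_k=o(1)\,4^k\sigma^{-3/2}$. So does the boundary term at $\varrho=\sqrt\sigma$. Note that $\sum z_k=o(\sigma^{-1/2})$.

Taking $S=\nabla G$ and $w=\min\{\varrho/2^j,2^j/\varrho\}^{1/2}$, we obtain
\[
b_j\le C2^{-(j-j_0)/2}b_{j_0}+C\sum_{k\ge j_0}2^{-|j-k|/2}(\kappa_ku_k+z_k).
\]
The Poincar\'e inequality for $|G|$ on consecutive annuli gives $u_j\le C\sum_{k\ge j}b_k+o(\sigma^{-1/2})$. We sum, and absorb the term $C(\sum_{k\ge j}\kappa_k)X_j$. This yields
\begin{equation}\label{X}
X_j\le C2^{-(j-j_0)/2}b_{j_0}+C\sum_{j_0\le k<j}2^{-(j-k)/2}\kappa_kX_k+o(\sigma^{-1/2}).
\end{equation}
Let a bar denote the upper limit, as $i\to\infty$, of $\sigma^{1/2}$ times a quantity. For fixed $k$ we have $\limsup\kappa_k\le C2^{-ak/2}$. The discrete Gronwall lemma and (\ref{X}) therefore give $\bar X_j\le C2^{-j/2}$.

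Next take $S=G$ on the neck $\{2^{j_0}\le\varrho\le2^{l+1}\}$, with $l$ fixed. Use the weight with $\beta=1+a$ for $\varrho<2^j$ and $\beta=-\frac34$ for $\varrho>2^j$. We get
\[
\bar u_j\le C2^{-(2+a)j}+C2^{(l-j)/4}\bar u_l .
\]
Since $\bar u_l\le C2^{-l/2}$, letting $l\to\infty$ gives $\bar u_j\le C2^{-(2+a)j}$.

Now replace $\zeta$ by a cutoff supported in $I_8$ and equal to $1$ on $I_7$. By (\ref{interior}), the new $\bar b_j$ obeys the same bound. Then (\ref{X}), with $j$ in place of $j_0$, gives $\bar X_j\le C2^{-(2+a)j}$. Finally, interior estimates for the equation of $\nabla G$ bound the $L^2(I_5)$ norm of $\sup_{A_j}r|\nabla Ric|_{40}$ by the quantities $b_k+\kappa_ku_k$ with $|k-j|\le1$. Summing over $j$ proves Claim 2.

\medskip
From now on $\Lambda$ is large. At time $0$, choose an almost flat chart $\{\frac12\le|x|\le8\}/\Gamma$ on the outer neck, with $\Lambda$ as the unit of length. By Claim 2, $\Lambda^{-2}\int_{I_5}e\,dt\le C\Lambda^{-2}$. By Lemma 2.5, the metric therefore stays almost flat in this fixed chart throughout $I_5$.

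For each $t\in I_5$, extend the chart along the neck by Lemma 2.9(iii). Let $\bar g(t)$ be obtained by cutting off $g(t)-g_E$ in $\{\frac12\le|x|\le1\}$, with a fixed cutoff, and again at the radius $\sqrt\sigma$. By Claim 1, $\sum_j\|\bar g-g_E\|_j$ is small. In the chart, $\partial Ric$ and $\nabla Ric$ differ by Christoffel terms. These contribute at most $Ce(t)\sum_j\|\bar g-g_E\|_j$ to the sum in Lemma 2.11. The outer cutoff contributes $C\Lambda^2\eta_i/\sigma$. So Lemma 2.11 provides a $Ce(t)$-end $\hat g(t)$.

Let $\Omega'\subset M$ be the fixed domain bounded by the sphere $|x|=2$. It satisfies $\{r\le\Lambda\}\subset\Omega'\subset\{r\le3\Lambda\}$. Attach $\hat g(t)$ to $(\Omega',g(t))$, and let $E(t)$ be the value of $E$ in the units where $\ell(0)=1$.

Put $\tilde m(t)=\sup_{\{r\le\Lambda^2\}}r^2|Ric|_2$. By (\ref{pick}) and Claim 2 (applied with $2^{j_0+5}$ in place of $\Lambda$), we have $\int_{I_5}\tilde m^2\le C_\Lambda/\sigma$. By the Hardy--Littlewood maximal inequality, there are $t_1\in[-2\sigma,-\sigma]$ and $t_2\in[\sigma,2\sigma]$ such that, for $t=t_1$ and $t=t_2$,
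\begin{equation}\label{good}
e(t)\le\frac{C_\Lambda}\sigma,\qquad\int_{t-h}^t\tilde m^2\le\frac{C_\Lambda h}{\sigma^2}\quad(0<h\le\sigma).
\end{equation}

\head{Claim 3} $\displaystyle\int_{t_1}^{t_2}\int_{\Omega'}(2|Ric|^2-R^2)\le E(t_2)-E(t_1)+\frac{C\Lambda^{-2a}+o(1)}\sigma$.

\medskip
Work in the unit $\Lambda$, and let $t<t'\le t+3$. For $s\in[t,t']$ consider $\hat g(t)+\chi\,(\bar g(s)-\bar g(t))$, where $\chi$ is $1$ on $B_2$ and $0$ outside $B_3$. Attach it to $(\Omega',g(s))$. It is a $Ce'$-end with $e'=e(t)+e(s)+\int_t^{t'}e$. By (\ref{var}), the derivative of $E$ along this path is
\[
\int_{\Omega'}(2|Ric|^2-R^2)+O(e'e(s)).
\]
At $s=t'$ this end coincides with $\hat g(t')$ on $B_2$. Lemma 2.10 gives
\[
E(t')-E(t)=\int_t^{t'}\int_{\Omega'}(2|Ric|^2-R^2)+O\Big(e(t)^2+e(t')^2+\int_t^{t'}e^2\Big).
\]
In each unit interval between $t_1$ and $t_2$, choose a time at which $e^2$ is at most its mean over that interval. Sum over the resulting partition and scale back. The total error is at most $C\int e^2+C_\Lambda\sigma^{-2}$, and Claim 2 applies.

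\head{Claim 4} $E(t_1)=o(1/\sigma)$ {\it and} $E(t_2)=o(1/\sigma)$.

\medskip
Let $t$ be one of these times, and put $\varepsilon=1/\sigma$. Here constants may depend on $\Lambda$ and on a subsequence. It suffices to prove the claim along a subsequence as in Lemma 2.4.

By (\ref{interior}) and (\ref{good}), $r^2|Ric|_k\le C\varepsilon$ on $\Omega'$. By Lemma 2.10 and (\ref{good}), the attached end satisfies the hypotheses of Theorem 2.2 with $q=\frac32$. It subconverges to a Ricci-flat end. It remains to treat the inner necks.

On an inner neck let $d=\min\{\log(\lambda_p/\varrho),\log(\varrho/\lambda_c)\}$. Consider a point with $d$ large and $\varrho=s$. Put $B=c\min\{e^d,\varepsilon^{-1/8}\}$, with $c$ small. By Lemma 2.4, all annuli in $\{s/B\le\varrho\le Bs\}$ are as flat as Lemma 2.5 requires. By (\ref{good}), the integral in that lemma over $[t-B^2s^2,t]$ is at most $CB^4\varepsilon\le C\varepsilon^{1/2}$. So this part of the neck persists over that interval. Parts (i) and (ii) of Lemma 2.9 now give, at time $t$,
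\begin{equation}\label{floor}
r^2|Ric|_k\le C\varepsilon\,(e^{-ad}+\varepsilon^{a/8}),\qquad r^2|Rm|_k\le C(e^{-ad/2}+\varepsilon^{1+a/8}).
\end{equation}

Put $L=\frac4a\log\frac1\varepsilon$ and $\gamma=a^2/32$, so that $e^{-aL/2}=\varepsilon^2$ and $e^{-\gamma L}=\varepsilon^{a/8}$. Where $d\le L+10$, (\ref{floor}) gives
\begin{equation}\label{decay}
r^2|Ric|_k\le C\varepsilon e^{-\gamma d},\qquad r^2|Rm|_k\le Ce^{-\gamma d}.
\end{equation}
If $d$ exceeds $L+10$ somewhere on a neck, we shorten that neck. By (\ref{floor}) and Lemma 2.9(iii), its two annuli at $d=L$ are $C\varepsilon^{1+a/8}$-close to flat annuli with the same group. Remove the part between them. Enlarge the whole subtree below by the constant factor which makes the two annuli equally large, and glue them with a cutoff. The gluing creates a scaled curvature of size $C\varepsilon^{1+a/8}$. So (\ref{decay}) holds on all the inner necks of the new metric.

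The new metric differs from the old one only in regions of scale $O(e^{-L})$. In both metrics these regions satisfy $|R|\le C\varepsilon r^{-2}$ and the volume bound (a). Hence $E$ changes by $O(\varepsilon e^{-2L})=o(\varepsilon)$.

Lemma 2.9(iii) supplies neck charts with $g-g_E=O(e^{-\gamma d})$.Along a further subsequence, these converge at each vertex scale to end charts of that vertex. All joining lengths tend to infinity, and the groups on the edges are nontrivial. Thus Theorem 2.2 applies to the new metrics, and Claim 4 follows.

\medskip
We can now finish. Sums over $h$ below run over powers of $2$. For $H\le\Lambda^2$, Fubini's theorem and (a) give
\[
\sum_{h\le H}\int_{t_1}^{t_2}F(h,t)\,dt\le2\int_{t_1}^{t_2}\int_{\{r\le H\}}|Ric|^2+C\sum_{h\le H}\int_{t_1-h^2}^{t_1}\tilde m^2 .
\]
By (\ref{good}), the last sum is $o(1/\sigma)$. By Lemma 2.7 and (a),
\[
\int_{\{r\le3\Lambda\}}R^2\le C\theta\sum_{h\le2^{N+3}\Lambda}F(h,t).
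\]
Fix $\theta$ with $2C\theta\le1$. This fixes $N$, and we take $\Lambda\ge2^{N+3}$. By Claim 2, the region $\{\Lambda\le r\le2^{N+3}\Lambda\}$ contributes at most $(C\Lambda^{-2a}+o(1))/\sigma$ to $\iint|Ric|^2$. Hence
\[
\int_{t_1}^{t_2}\int_{\Omega'}R^2\le\int_{t_1}^{t_2}\int_{\Omega'}|Ric|^2+\frac{C\Lambda^{-2a}+o(1)}\sigma .
\]
Together with Claims 3 and 4, this gives
\[
\int_{t_1}^{t_2}\int_{\Omega'}|Ric|^2\le\frac{C\Lambda^{-2a}+o(1)}\sigma .
\]
On the other hand, for large $\Lambda$, (\ref{interior}) gives $m(t)^2\le C\sum_{h\le\Lambda}F(h,t)$. Since $J\subset[t_1,t_2]$, we conclude from (\ref{pick}) that
\[
c_0\le C\Lambda^{-2a}+o(1).
\]
This is false if we take first $\Lambda$ and then $i$ large. Hence (\ref{goal}) holds, and Theorem A-1 is proved. \qed

\section{Convergence}

If $|Rm|$ is bounded on $M\times[0,T)$, the flow extends by the derivative estimates of [Sh]. Suppose that it does not extend. By Theorem A-1 there are points $(x_k,t_k)$ with $t_k\to T$ and
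\[
R(x_k,t_k)\ge\tfrac12\delta_0s_k^{-2},\qquad s_k=\min\{r(x_k,t_k),\sqrt{T-t_k}\}.
\]
By the local regularity of Subsection 2.1, there is $c=c(Y)>0$ such that
\begin{equation}\label{cyl}
R\ge cs_k^{-2}\quad\mbox{on}\quad B(x_k,cs_k,t_k)\times[t_k-c^2s_k^2,t_k].
\end{equation}
Each time slice of this cylinder has volume at least $c's_k^4$, where $c'=c'(Y)>0$.

\subsection{Type A}

\noindent{\bf Proof of Theorem A-2}\medskip

If the flow does not extend, the integral of $R_+^3$ over each cylinder (\ref{cyl}) is at least $c^5c'$. The time intervals of these cylinders tend to $T$. Hence the total integral is infinite. \qed

\subsection{Type B}

\noindent{\bf Proof of Theorem B-1}\medskip

Suppose that the flow does not extend. Since $s_k^2\le T-t_k$, the first quantity is at least $\delta_0/2$. Taking $\lambda=\frac12cs_k^{-2}$ in (\ref{cyl}) shows that the second is at least $c^5c'/8$. The time slice $t_k$ of (\ref{cyl}) shows that the third is at least $c^2c'$. Let $\delta_1$ be the least of these three numbers. \qed

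\noindent{\bf Proof of Theorem B-2}\medskip

If the flow does not extend, then $\|R_+\|_{L^p}\ge c''s_k^{-2+4/p}$ during the time interval of (\ref{cyl}), with $c''>0$ independent of $k$. Since $(2-4/p)p_*=2$, these intervals contribute a fixed positive amount each to $\int\|R_+\|_{L^p}^{p_*}dt$. They tend to $T$, so the integral diverges. \qed

\end{document}
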